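\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\let\wh=\widehat
\let\wt=\widetilde

\begin{document}

\title{Primes, zeros, positivity:\\ the Selberg class up to small perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which Euler products agree at the primes, up to an error $O(p^{-\delta})$, with an element of the Selberg class. The supremum of the possible $\delta<\frac12$ is exactly the distance by which the product can be continued, with polynomial growth, from $\Re(s)=1$ towards the critical line. The functional equation may be taken to involve only a power of $Q^{1-2s}\frac{\Gamma(1-s)}{\Gamma(s)}$, and any set of zeros of logarithmic density may be imposed in the remaining strip. We also determine which Euler products agree in this sense with an element satisfying the Riemann hypothesis: the only obstruction is a form of Weil positivity. This part uses the recently obtained zero-free half-plane for the Riemann zeta function. For the coefficients $\pm(\log 2p)^{-\kappa}$ with random signs, a functional equation can always be arranged, and the Riemann hypothesis can be arranged if and only if $\kappa\geq\frac12$. An appendix extends the first result to polynomial Euler factors with roots of modulus one.
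\end{abstract}

\begin{quote}\footnotesize
keywords: Selberg class; Self-reciprocal measures; Weil positivity; Random Euler products.
\end{quote}

{\small\tableofcontents}

\setlength{\parskip}{6pt}

\section{Introduction (what a functional equation knows)}

This section describes the question and its background. The precise statements are gathered in section \ref{sec:2}.

The Dedekind zeta function of $\QQ(i)$ is an Euler product, and it satisfies
\begin{equation}
\pi^{-s}\zeta_{\QQ(i)}(s)=\chi(s)\,\pi^{s-1}\zeta_{\QQ(i)}(1-s),\qquad \chi(s)=\frac{\Gamma(1-s)}{\Gamma(s)} .
\end{equation}
Burnol \cite{scatt} reads this equation as the invariance of a distribution under the transform with kernel $J_0(2\sqrt{xy})$. He realizes $\chi$ as a scattering matrix and describes completely the associated spaces of entire functions. These spaces depend on $\chi$ alone and do not see the primes. Behind their study (see \cite{hab}) stands a more basic question: what does a functional equation tell us about an Euler product, and about its zeros?

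The usual setting for this question is the class $\cS$ of Selberg \cite{selberg}, and the expected answer is that the two structures together are very rigid. The elements of $\cS$ have been conjectured to have integer degree, to obey orthonormality relations, and to satisfy the Riemann hypothesis \cite{selberg,cg}. In degree less than two they have been classified by Conrey and Ghosh \cite{cg} and Kaczorowski and Perelli \cite{kp}. Booker \cite{booker} and Oliver \cite{oliver} extended the classification to a setting based on the explicit formula.

Each structure taken alone is known to be flexible. For functional equations this goes back to Hecke \cite{hecke} and to Davenport and Heilbronn \cite{dh}; see also \cite{knopp,gx}. For Euler products, Seip \cite{seip}, Bochkov and Romanov \cite{br} and Andersson \cite{andersson} have shown how freely the zeros may be chosen.

We shall answer the question when the degree is left free and the coefficients at the primes are considered up to $O(p^{-\delta})$. The functional equation then says that the product continues beyond $\Re(s)=1$ with polynomial growth, \emph{and it says nothing more}. The functional equation together with the Riemann hypothesis says that a certain harmonic function is positive, \emph{and nothing more}. So every Euler product whose partial sums have an asymptotic formula with a power saving is a small perturbation of an element of $\cS$. The positivity, in contrast, is a severe condition which random signs do not meet.

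The method is to choose the zeros first. A high power of $\chi$ supplies a large positive measure of ``fractional zeros''. We round it to unit masses in such a way that the error made at height $T$ affects only the frequencies $\log x$ with $x$ larger than a high power of $T$. There the primes are dense enough to absorb the error.

Several ideas are borrowed. Rounding a Riesz measure while keeping centers of mass is standard in potential theory \cite{yul}. Fixed point theorems were used for quadratures with equal weights in \cite{brv}. The Fourier interpolation results of \cite{brs,kns} suggest that dense enough nodes leave room for many summation formulas. Huxley's theorem \cite{huxley} plays here the part that primes in short intervals play in \cite{seip,br}.

Our functional equations have large degree. We prove nothing about a given small degree, nor about the zeros of automorphic $L$-functions.

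\section{The distance from an Euler product to the Selberg class}\label{sec:2}

We write $s=\sigma+it$ and
\[
L(t)=\log(e+|t|),\qquad f^\#(s)=\overline{f(1-\overline s)},\qquad G(s)=Q^s\,\Gamma(s).
\]
An \emph{Euler product} is a Dirichlet series $P(s)=\sum a_P(n)n^{-s}$ with $a_P(1)=1$ and $a_P(n)=O_\epsilon(n^\epsilon)$, such that $\log P(s)=\sum b_P(n)n^{-s}$ with $b_P$ supported on prime powers and $b_P(n)=O(n^\vartheta)$ for some $\vartheta<\frac12$. A \emph{gamma factor} is a function $\gamma(s)=q^s\prod_{j=1}^r\Gamma(\lambda_js+\mu_j)$ with $q,\lambda_j>0$ and $\Re(\mu_j)\geq0$. Its degree is $2\sum\lambda_j$. An Euler product $F$ belongs to $\cS$ if $(s-1)^mF(s)$ is entire of finite order for some integer $m\geq0$, and $\gamma F=\omega\,(\gamma F)^\#$ for some gamma factor $\gamma$ and some $\omega$ of modulus one. It satisfies the Riemann hypothesis if it has no zero in $\sigma>\frac12$.

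Two Euler products are \emph{$\delta$-close} if $a_F(p)-a_P(p)=O(p^{-\delta})$. We let $\theta(P)\in[\frac12,1]$ be the infimum of the $\theta>\frac12$ such that, for some $m$ and $B$, the function $(s-1)^mP(s)$ is holomorphic and $O(|s|^B)$ in $\sigma>\theta$.

\begin{theorem}\label{thm:main}
Let $P$ be an Euler product and let $0<\delta<\frac12$. If some element of $\cS$ is $\delta$-close to $P$, then $\theta(P)\leq1-\delta$.

Conversely, suppose $\theta(P)<1-\delta$. Let $\gamma_0$ be any gamma factor. Let $Z$ be any multiset in a closed substrip of $\delta<\sigma<1-\delta$, with $O(L(t))$ points of imaginary part in $[t,t+1]$. For every large enough $Q$, and then every large enough integer $n$, there are numbers $c_p=O(p^{-\delta})$ such that
\begin{equation}\label{eq:F}
F(s)=P(s)\exp\Big(\sum_pc_p\,p^{-s}\Big)
\end{equation}
belongs to $\cS$, has the gamma factor $G^n\gamma_0$, and vanishes on $Z$ with at least the given multiplicities.
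\end{theorem}

The density condition on $Z$ is necessary, as it holds for the zeros of every element of $\cS$.

\begin{corollary}\label{cor}
An Euler product $P$ is $\delta$-close to an element of $\cS$ for some $\delta>0$ if and only if $\sum_{n\leq x}a_P(n)=xR(\log x)+O(x^{1-\epsilon})$ for some polynomial $R$ and some $\epsilon>0$.
\end{corollary}

Indeed such a formula is equivalent to $\theta(P)<1$. One direction is partial summation. For the other, one smooths the sum over a length $x^{1-2\epsilon}$, with $\epsilon$ small, and shifts the contour in Perron's formula.

Let us say that $P$ has \emph{property} (W) if, for some integer $m\geq0$, the function $P_1(s)=(s-1)^mP(s)$ is holomorphic without zeros in $\sigma>\frac12$ and satisfies there
\begin{equation}\label{eq:W}
\Re\frac{P_1'}{P_1}(s)\geq-C\,L(t).
\end{equation}
This is Weil's positivity, in the form $\Re(\xi'/\xi)\geq0$ studied in \cite{lagarias}, with an unspecified multiple of the archimedean term added. Nothing is assumed on the critical line or to its left.

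\begin{theorem}\label{thm:rh}
Every element of $\cS$ satisfying the Riemann hypothesis has property {\rm(W)}.

Conversely, let $P$ be an Euler product with property {\rm(W)}. Let $0<\delta<\frac12$, let $Q\geq8$, and let $\gamma_0$ be any gamma factor. For every large enough $n$ there are $c_p=O(p^{-\delta})$ such that \eqref{eq:F} belongs to $\cS$, has the gamma factor $G^n\gamma_0$, and satisfies the Riemann hypothesis.
\end{theorem}

\begin{theorem}\label{thm:random}
Let $\kappa\geq0$ and $a_p=\varepsilon_p(\log2p)^{-\kappa}$, where the $\varepsilon_p=\pm1$ are independent fair signs. Almost surely the following hold.
\begin{enumerate}
\item[(a)] For every $\delta<\frac12$ there is an $F\in\cS$ with $a_F(p)=a_p+O(p^{-\delta})$.
\item[(b)] If $\kappa\geq\frac12$, this $F$ can be chosen to satisfy the Riemann hypothesis.
\item[(c)] If $\kappa<\frac12$, every $F\in\cS$ with $a_F(p)=a_p+O(p^{-\delta})$ for some $\delta>0$ has $T^{1+o(1)}$ zeros in $\sigma>\frac12$, $|t|\leq T$.
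\end{enumerate}
\end{theorem}

The converse part of Theorem \ref{thm:rh}, and Theorem \ref{thm:random}(b), use the theorem of the preprint \cite[Thm 1.1]{qrh} (see also \cite{liu}) that $\zeta(s)\neq0$ for $\sigma>\frac78$.\footnote{Any zero-free half-plane $\sigma>\theta$ with $\theta<1$ would serve. It enters only through Lemma \ref{lem:sample}.} The other statements do not depend on it.

Two special cases show the range of Theorem \ref{thm:main}. For $P=1/\zeta$, the number $\theta(P)$ is the supremum of the real parts of the zeros of $\zeta$. So the Riemann hypothesis for $\zeta$ is equivalent to the existence, for each $\delta<\frac12$, of an $F\in\cS$ with $a_F(p)=-1+O(p^{-\delta})$. For $P=1$, $\delta=\frac15$, $\gamma_0=\Gamma(\sqrt2\,s)$ and $Z=\{\frac34\}$, we get an element of irrational degree, vanishing at $\frac34$, with $\sum|a_F(p)|^2/p<\infty$. None of the three conjectures recalled in the introduction holds for it.

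The degree cannot stay bounded as $\delta\to\frac12$. An element of degree $d>0$ has abscissa of absolute convergence at least $\frac12+\frac1{2d}$ \cite{kp6}. So $P=1$ and $Z\neq\emptyset$ force $d\geq1/(1-2\delta)$.

We end this section with the easy half of Theorem \ref{thm:main}. One has $b_P(p)=a_P(p)$. For fixed $j$, $b_P(p^j)$ is a polynomial in $a_P(p),\dots,a_P(p^j)$, hence is $O(p^\epsilon)$. Using the exponent $\vartheta$ for large $j$ we obtain
\begin{equation}\label{eq:powers}
\sum_p\sum_{j\geq2}\frac{|b_P(p^j)|}{p^{j\sigma}}<\infty\quad(\sigma>\tfrac12),\qquad
\sum_p\sum_{j\geq3}\frac{|b_P(p^j)|\log p^j}{p^{j/2}}<\infty .
\end{equation}
In particular $P$ has no zero in $\sigma>1$. If $F\in\cS$ is $\delta$-close to $P$, the series $\log(P/F)$ converges absolutely for $\sigma>1-\delta$. As $F$ has polynomial growth in vertical strips (Phragm\'en--Lindel\"of), $\theta(P)\leq1-\delta$.

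We also note that \eqref{eq:F} is an Euler product whenever the $c_p$ are bounded. Indeed the coefficients of the second factor are multiplicative and bounded on prime powers, hence $O(n^\epsilon)$.

\section{Poisson integrals and measures made of unit masses}\label{sec:3}

In this section measures on $\RR$ are assumed to satisfy $\int(1+t^2)^{-1}|d\mu|<\infty$, and functions are identified with densities. We put
\[
\cP\mu(z)=\int_\RR\Re\frac1{z-it}\,d\mu(t)\qquad(\Re(z)>0),
\]
which is $\pi$ times the Poisson integral. For bounded $w$ we define $\cP(w'')$ by letting the two derivatives act on the kernel. If $\varrho=O(L)$ then $\cP\varrho(z)=O(\log(e+|z|))$. With $\wt f(u)=\int e^{iut}f(t)\,dt$ we have
\begin{equation}\label{eq:poisson}
\cP(e^{-iut})(z)=\pi e^{-uz}\quad(u>0),\qquad
\cP f(z)=\Re\int_0^\infty\wt f(u)e^{-zu}\,du .
\end{equation}
In the second formula $f$ is real, and is either integrable or a compactly supported distribution.

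\begin{lemma}\label{lem:fe}
Let $Y$ be a multiset in $0\leq\sigma\leq1$, invariant under $\rho\mapsto1-\overline\rho$, with $\sum(1+|\rho|^2)^{-1}<\infty$. Let $\xi$ be holomorphic without zeros in $\sigma>2$, and suppose that there
\begin{equation}\label{eq:hadamard}
\Re\frac{\xi'}{\xi}(s)=\sum_{\rho\in Y}\Re\frac1{s-\rho}.
\end{equation}
Then $\xi$ is entire of finite order, its multiset of zeros is $Y$, and $\xi=\omega\xi^\#$ with $|\omega|=1$.
\end{lemma}

To see this, put $z=s-\frac12$ and $z_\rho=\rho-\frac12$. Let $\xi_0=\prod(1-z/z_\rho)e^{z/z_\rho}$, the factor being replaced by $iz$ when $z_\rho=0$. This product has finite order and $\xi_0^\#=\xi_0$. The sum $\sum\Re(1/z_\rho)$ converges absolutely and vanishes by symmetry, so $\xi_0$ satisfies \eqref{eq:hadamard}. Hence $\xi=Ce^{i\lambda z}\xi_0$ with $\lambda$ real. As $e^{i\lambda z}$ is invariant under $\#$, the lemma follows.

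We now round a measure to unit masses. Let $\cK$ be the set of $1$-Lipschitz functions $w$ on $\RR$ with $0\leq w\leq1/L$. It is convex, and compact for locally uniform convergence.

Let $\mu\geq2L\,dt$. Let $M$ be its distribution function, with $M(0)=0$, and let $q(x)=\inf\{t:M(t)\geq x\}$. The function $q$ is continuous and nondecreasing, and it carries Lebesgue measure to $\mu$. For $k\in\ZZ$ we put $I_k=[q(k),q(k+1)]$ and
\[
t_k=\int_k^{k+1}q(x)\,dx,\qquad W_k(t)=\int_k^{k+1}(t-q(x))_+\,dx-(t-t_k)_+ .
\]
Then $W_k\geq0$ by convexity, and $W_k$ vanishes outside the interior of $I_k$. Its derivative is a difference of two probability distribution functions, so $W_k$ is $1$-Lipschitz.

The interior of $I_k$ has $\mu$-mass at most $1$. Hence $|I_k|\leq\frac12$, so that $L$ varies on $I_k$ by a factor less than $2$. It follows that $|I_k|\leq1/L(t)$ for $t\in I_k$. Therefore $w_\mu=\sum W_k$ belongs to $\cK$. Moreover $\sum(1+t_k^2)^{-1}<\infty$, and summing over $k$ gives
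\begin{equation}\label{eq:round}
\sum_k\Re\frac1{z-it_k}=\cP\mu(z)-\cP(w_\mu'')(z).
\end{equation}

Part of the error in \eqref{eq:round} can be fed back into $\mu$. Let $\cT$ map $\cK$ to real measurable functions. We call it \emph{admissible with constant $C$} if $|\cT w|\leq CL$, and if $\cT w$ converges pointwise whenever $w$ converges in $\cK$, the limit being the image of the limit.

Suppose $\mu\geq(C+2)L\,dt$. Then $w\mapsto w_{\mu+\cT w}$ maps $\cK$ into itself, and it is continuous. Indeed, if $w$ converges, the distribution functions of $\mu+\cT w$ converge locally uniformly, by dominated convergence. As they increase at rate at least $2$, the functions $q$ converge locally uniformly too, and hence so do the locally finite sums $\sum W_k$. The Schauder--Tychonoff theorem gives a fixed point, and we have proven:

\begin{lemma}\label{lem:fix}
Let $\cT$ be admissible with constant $C$, and let $\mu\geq(C+2)L\,dt$. There are $w\in\cK$ and real numbers $t_k$, with $\sum(1+t_k^2)^{-1}<\infty$, such that
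\[
\sum_k\Re\frac1{z-it_k}=\cP\mu(z)+\cP(\cT w)(z)-\cP(w'')(z).
\]
\end{lemma}

What we feed back is the low frequency part of $w''$. Fix $0<\eta\leq\frac1{16}$. For a function $H$ of class $C^2$ vanishing on $(-\infty,3]$ we put
\[
\|H\|_\eta=\sup_u\;e^{-\eta u}\big(|H(u)|+|H'(u)|+|H''(u)|\big).
\]
Let $A=4/\eta$. Let $k$ be a real even Schwartz function such that $\wt k$ has compact support and equals $1$ on $[-1,1]$, and let $k_R(t)=Rk(Rt)$. For $w\in\cK$ and $j\geq1$, let $w_j$ be $w$ times the indicator function of $\{j\leq L<j+1\}$. We define
\begin{equation}\label{eq:split}
\cT_0w=\sum_{j\geq1}w_j*k_{Aj}'',\qquad
H_w(u)=-u^2\sum_{j\geq1}\Big(1-\wt k\big(\tfrac u{Aj}\big)\Big)\wt{w_j}(u)\quad(u>0),
\end{equation}
and $H_w(u)=0$ for $u\leq0$.

Consider the first series at a point $t$. As $|w_j|\leq1/j$, each of the at most five terms with $|j-L(t)|\leq2$ is bounded by $A^2j\|k''\|_1$. For the other $j$, the support of $w_j$ is at distance at least $e^j/2$ from $t$, and the term is $O_\eta(e^{-j})$. So the series converges absolutely, uniformly in $w$, and $\cT_0$ is admissible with a constant depending only on $\eta$.

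In the second series only the $j<u/A$ contribute, so $H_w$ vanishes for $u\leq A$. The function $\wt{w_j}$ and its first two derivatives are $O(e^{3j})$. Hence $\|H_w\|_\eta\leq C_\eta$. Applying \eqref{eq:poisson} to $w_j''$ and to $w_j*k''_{Aj}$, and summing over $j$, we obtain
\begin{equation}\label{eq:split2}
\cP(w'')(z)=\cP(\cT_0w)(z)+\Re\int_0^\infty H_w(u)e^{-zu}\,du\qquad(\Re(z)>\eta).
\end{equation}
With Lemma \ref{lem:fix} this gives:

\begin{proposition}\label{prop:unit}
For $0<\eta\leq\frac1{16}$ there are constants $D_\eta$ and $C_\eta$ with the following property. For every $\mu\geq D_\eta L\,dt$ there are real numbers $t_k$, with $\sum(1+t_k^2)^{-1}<\infty$, and a function $H$, with $\|H\|_\eta\leq C_\eta$, such that
\[
\sum_k\Re\frac1{z-it_k}=\cP\mu(z)-\Re\int_0^\infty H(u)e^{-zu}\,du\qquad(\Re(z)>\eta).
\]
\end{proposition}

\section{Completing an Euler product with zeros on two lines}\label{sec:4}

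We take up the converse part of Theorem \ref{thm:main}. Choose
\[
\theta(P)<\theta_0<\theta_1<\beta<\sigma_0<1-\delta
\]
such that $Z$ lies in $1-\theta_1\leq\sigma\leq\theta_1$. Choose $m$ such that $P_1=(s-1)^mP$ is holomorphic and of polynomial growth in $\sigma\geq\theta_0$. Let $Y_0$ consist of $Z$, of the zeros of $P_1$ in $\sigma\geq\theta_1$, and of the images of all these under $\rho\mapsto1-\overline\rho$, multiplicities being added.

As $|P_1(2+it)|$ is bounded below, Jensen's formula shows that $Y_0$ has $O(L(t))$ points of imaginary part in $[t,t+1]$. Landau's lemma \cite[Lemma 6.3]{mv}, for the discs of center $2+it$ and radii $2-\beta<2-\theta_1<2-\theta_0$, gives
\[
\frac{P_1'}{P_1}(s)=\sum_{P_1(\rho)=0,\ |\rho-2-it|\leq2-\theta_1}\frac1{s-\rho}+O(L(t))\qquad(\beta\leq\sigma\leq2).
\]
These zeros belong to $Y_0$, and the remaining points of $Y_0$ are at distance at least $\beta-\theta_1$ from $s$.

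For an integer $n_1\geq m$ we put $\xi_P=s^mP_1\,G^{n_1}\gamma_0$ and
\[
h(s)=\Re\frac{\xi_P'}{\xi_P}(s)-\sum_{\rho\in Y_0}\Re\frac1{s-\rho}.
\]
This function is harmonic in $\sigma>\theta_1$. By the above, and by direct estimation when $\sigma\geq2$,
\begin{equation}\label{eq:h}
h(s)=n_1\Re\frac{G'}G(s)+O(\log(e+|s|))\qquad(\sigma\geq\beta),
\end{equation}
with a constant independent of $n_1$ and $Q$. A harmonic function of logarithmic growth in a closed half-plane is the Poisson integral of its boundary values. So $h(\beta+z)=\frac1\pi\cP h_\beta(z)$, where $h_\beta(t)=h(\beta+it)$.

We need a representation which is symmetric about the critical line. Put $a=2\beta-1>0$, and let $\ell$ be the real function with $\wt\ell(u)=(1+e^{a|u|})^{-1}$. It is $O((1+t^2)^{-1})$ and has integral $\frac12$. Let $\varrho=\frac1\pi(h_\beta-\ell*h_\beta)$. Replacing $z$ by $z+a$ in $\cP\varrho$ amounts to convolving $\varrho$ with the Poisson kernel, whose transform is $e^{-a|u|}$. Since $(1+e^{-a|u|})(1-\wt\ell(u))=1$, we find
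\begin{equation}\label{eq:twolines}
h(s)=\cP\varrho(s-\beta)+\cP\varrho(s-1+\beta)\qquad(\sigma>\beta).
\end{equation}

By Stirling's formula $\Re\frac{G'}G(\beta+it)=\log Q+L(t)+O(1)$. Also $\ell*L=\frac12L+O_\beta(1)$. So \eqref{eq:h} gives
\[
\pi\varrho(t)=\tfrac12n_1\big(\log Q+L(t)+O_\beta(1)\big)+O(L(t)).
\]
Fix $\eta<\min(\frac1{16},\sigma_0-\beta)$. If $Q$ is large enough to absorb the term $O_\beta(1)$, then $\varrho\geq D_\eta L$ for all large $n_1$.

Let $t_k$ and $H$ be given by Proposition \ref{prop:unit} for $\mu=\varrho\,dt$. Let $Y$ consist of $Y_0$ and of the points $\beta+it_k$ and $1-\beta+it_k$. Define a measure $g$ on $[1,\infty)$ by its right Mellin transform:
\[
\wh g(s)=\int x^{-s}\,dg(x)=\int_0^\infty\frac{H(u)}u\big(e^{\beta u}+e^{(1-\beta)u}\big)e^{-su}\,du .
\]
Using the proposition at $z=s-\beta$ and at $z=s-1+\beta$, and then \eqref{eq:twolines}, we get for $\sigma>2$
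\[
\sum_{\rho\in Y}\Re\frac1{s-\rho}=\Re\frac{\xi_P'}{\xi_P}(s)+\Re\,\wh g\,'(s).
\]
Lemma \ref{lem:fe} now applies, and we have obtained:

\begin{proposition}\label{prop:cont}
For all large $Q$ and $n_1$ there is a measure $g$ on $[1,\infty)$ such that $\xi_1=\xi_P\,e^{\wh g}$ is entire of finite order, vanishes on $Z$, and satisfies $\xi_1=\omega\xi_1^\#$. The integral $\int x^{-\sigma_0}|dg|$ is bounded independently of $Q$ and $n_1$.
\end{proposition}

The factor $e^{\wh g}$ is not a Dirichlet series. We shall remove it by means of a second functional equation.

\section{Self-reciprocal measures and the return to the primes}\label{sec:5}

Let $\cW$ be the Banach algebra of complex measures $v$ on $(0,\infty)$, under multiplicative convolution, with norm $\|v\|=\int x^{-\sigma_0}|dv|$. Its unit is the Dirac mass $\delta_1$, and $\wh v$ is defined on the line $\sigma=\sigma_0$. Fix $0<\tau<\min(\frac13,1-\delta-\sigma_0)$ and an integer $K\geq1/\tau$.

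We first move a point mass to the neighbouring primes. For $y>1$, consider the $N_y$ primes for which $\lambda_p=y^\tau\log(p/y)$ lies in $[0,1]$. Huxley's theorem \cite{huxley} gives $\pi(x+h)-\pi(x)\sim h/\log x$ uniformly for $x^{3/5}\leq h\leq x$. So $N_y\sim y^{1-\tau}/\log y$, and the $\lambda_p$ become equidistributed in $[0,1]$ as $y\to\infty$.

The matrix $(N_y^{-1}\sum_p\lambda_p^{i+j})_{0\leq i,j<K}$ thus tends to the Hilbert matrix, which is invertible. Hence, for $y\geq y_0$, there is a polynomial $R_y$ of degree less than $K$, with coefficients bounded uniformly in $y$, such that
\begin{equation}\label{eq:moments}
\frac1{N_y}\sum_pR_y(\lambda_p)=1,\qquad\frac1{N_y}\sum_pR_y(\lambda_p)\lambda_p^i=0\quad(0<i<K).
\end{equation}
We put $\nu_y=N_y^{-1}\sum_pR_y(\lambda_p)\delta_p$ for $y\geq y_0$, and $\nu_y=0$ for $0<y<y_0$. The operator $\Pi v=\int\nu_y\,dv(y)$ is bounded on $\cW$, say by $C_1\geq1$, and its values are measures on the primes. Only the $y\in[p/e,p]$ contribute to the mass at $p$, so
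\begin{equation}\label{eq:pointwise}
|\Pi v(\{p\})|\leq C\,p^{\sigma_0+\tau-1}\log p\;\|v\|\leq C'p^{-\delta}\|v\| .
\end{equation}

Write the Mellin transform of $\delta_y-\nu_y$ as $y^{-s}e_y(s)$. For $y\geq y_0$ we have $e_y(s)=1-N_y^{-1}\sum R_y(\lambda_p)\exp(-sy^{-\tau}\lambda_p)$. By \eqref{eq:moments} and Taylor's formula this is $O(|s|^Ky^{-\tau K})$ for $-1\leq\sigma\leq2$. With Cauchy's estimate we obtain, for all $y>0$,
\begin{equation}\label{eq:ey}
|e_y(s)|+|e_y'(s)|\leq C(1+|s|)^K\min(1,y^{-1})\qquad(0\leq\sigma\leq1).
\end{equation}
In the strip $1-\sigma_0\leq\sigma\leq\sigma_0$ one has $y^{-\sigma}\min(1,y^{-1})\leq y^{-\sigma_0}$. So for $v\in\cW$ the function
\[
E_v(s)=1+\int_0^\infty y^{-s}e_y(s)\,dv(y)
\]
is continuous and of polynomial growth in this strip, and holomorphic inside. On $\sigma=\sigma_0$ it is the transform of $\delta_1+v-\Pi v$.

Next we apply a self-reciprocal transform. Fix an integer $n_2$ with $n_2(2\sigma_0-1)\geq K+2$, and put
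\[
\cX(s)=\Big(\frac{G(1-s)}{G(s)}\Big)^{n_2}=\big(Q^{1-2s}\chi(s)\big)^{n_2}.
\]
By Stirling's formula and \eqref{eq:ey}, the function $\cX e_y^\#$ and its derivative have, on $\sigma=\sigma_0$, $L^2$ norms $O(Q^{-1}\min(1,y^{-1}))$. By Plancherel and Cauchy--Schwarz, $\cX e_y^\#$ is the transform of an element of $\cW$ whose norm obeys the same bound. Likewise $\cX=\wh{v_0}$ with $\|v_0\|=O(Q^{-1})$.

The function $y^{s-1}$ is the transform of $y^{-1}\delta_{1/y}$, which has norm $y^{\sigma_0-1}$, and $y^{\sigma_0-1}\min(1,y^{-1})\leq y^{-\sigma_0}$. Integrating against $d\overline v(y)$, we conclude that on $\sigma=\sigma_0$
\begin{equation}\label{eq:J}
\cX E_v^\#=\wh{v_0}+\wh{\cJ v},
\end{equation}
where $\cJ$ is a conjugate-linear operator on $\cW$ of norm $O(Q^{-1})$.

Let $0<r\leq(10\,C_1)^{-2}$, and take $Q$ so large that $\|v_0\|\leq r$ and $\|\cJ\|\leq\frac14$. Put $\cN(x)=e^x-\delta_1-x$ for $x\in\cW$. Given $g\in\cW$ with $\|g\|\leq r$, consider the equation
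\begin{equation}\label{eq:contraction}
v=-g+\cN(-\Pi v-g)-v_0-\cJ v .
\end{equation}
On the ball $\|v\|\leq4r$ we have $\|\Pi v+g\|\leq5C_1r$. So the term $\cN$ has norm at most $25C_1^2r^2\leq r/4$, and Lipschitz constant at most $10C_1^2r\leq\frac1{10}$. The right side of \eqref{eq:contraction} is therefore a contraction of this ball. Let $v$ be its fixed point, and $c=-\Pi v$. By \eqref{eq:J}, the equation says that
\begin{equation}\label{eq:match}
\exp(\wh c-\wh g)=E_v+\cX E_v^\#\qquad\text{on }\sigma=\sigma_0 .
\end{equation}

Suppose that $g$ is supported in $[1,\infty)$. Then $U=\exp(\wh c-\wh g)$ is bounded and continuous in $\sigma\geq\sigma_0$, and holomorphic inside. We define
\[
\xi_2=\begin{cases}G^{n_2}U&(\sigma\geq\sigma_0),\\
G^{n_2}E_v+(G^{n_2}E_v)^\#&(1-\sigma_0\leq\sigma\leq\sigma_0),\\
(G^{n_2}U)^\#&(\sigma\leq1-\sigma_0).\end{cases}
\]
By \eqref{eq:match} the definitions agree on the two lines. Morera's theorem then gives:

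\begin{proposition}\label{prop:primes}
There are $n_2$ and $r>0$ such that the following holds for all large $Q$. For every measure $g$ on $[1,\infty)$ with $\|g\|\leq r$ there is a measure $c=\sum c_p\delta_p$, with $c_p=O(p^{-\delta})$, such that $\xi_2=G^{n_2}\exp(\wh c-\wh g)$ is entire of finite order and $\xi_2=\xi_2^\#$.
\end{proposition}

We can now finish the proof of Theorem \ref{thm:main}. Let $g$ and $\xi_1$ come from Proposition \ref{prop:cont}. Choose an integer $N$, independent of $n_1$, with $\|g\|\leq Nr$, and apply Proposition \ref{prop:primes} to $g/N$. The measure $g$ cancels in the product:
\[
\xi_1\,\xi_2^N=\big(s(s-1)\big)^m\,G^{n}\gamma_0\,F,\qquad F=P\exp(N\wh c),\qquad n=n_1+Nn_2 .
\]
The left side is entire of finite order, vanishes on $Z$, and is invariant under $\#$ up to a constant of modulus one. The polynomial $s(s-1)$ is invariant under $\#$. As $n\geq m$, the function $1/(s^mG^n\gamma_0)$ is entire of finite order, hence so is $(s-1)^mF$. Thus $F\in\cS$ and $F$ vanishes on $Z$. Every large $n$ is obtained by varying $n_1$, and the theorem is proven.

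\section{Positivity and the Riemann hypothesis}\label{sec:6}

The first assertion of Theorem \ref{thm:rh} is classical. Let $F\in\cS$ satisfy the Riemann hypothesis, and let $m\geq0$ be the order of its pole. Then $\xi=(s(s-1))^m\gamma F$ is entire of order at most one, with all its zeros on the critical line. Hadamard's factorization and the functional equation give \eqref{eq:hadamard}, so $\Re(\xi'/\xi)\geq0$ in $\sigma>\frac12$. Stirling's formula then gives \eqref{eq:W} for $\sigma\leq2$, and for $\sigma\geq2$ it is trivial.

For the converse we cannot use Proposition \ref{prop:primes}, which does not locate the zeros of $\xi_2$. Instead we pass to the primes inside the fixed point argument of section \ref{sec:3}.

\begin{lemma}\label{lem:sample}
Let $0<\eta\leq\frac1{16}$. To each $H$ with $\|H\|_\eta<\infty$ one can attach a real function $\cR H$, with $|\cR H|\leq C\|H\|_\eta L$, such that for $\Re(z)>\eta$
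\[
\Re\int_0^\infty H(u)e^{-zu}\,du=\cP(\cR H)(z)+\Re\sum_p\frac{H(\log p)\log p}{p^{1+z}} .
\]
The map $w\mapsto\cR H_w$ is admissible.
\end{lemma}

Using the integer translates of one smooth function, write $H=\sum_{k\geq3}H_k$ with $H_k$ supported in $[k-1,k+1]$. Put
\[
\Delta_k(t)=\int H_k(u)e^{-iut}\,du-\sum_p\frac{H_k(\log p)\log p}{p^{1+it}} .
\]
The explicit formula reads
\[
\sum_n\frac{H_k(\log n)\Lambda(n)}{n^{1+it}}=\int H_k(u)e^{-iut}\,du-\sum_\rho\int H_k(u)e^{(\rho-1-it)u}\,du,
\]
where $\rho$ runs over all zeros of $\zeta$, the trivial ones included. By \cite{qrh} we have $\Re(\rho)\leq\frac78$. Two integrations by parts bound the term of $\rho$ by $O(\|H\|_\eta\,e^{(\eta-1/8)k}|\rho-1-it|^{-2})$, and $\sum_\rho|\rho-1-it|^{-2}=O(L(t))$. The higher prime powers contribute $O(\|H\|_\eta\,e^{(\eta-1/2)k})$. Hence
\[
|\Delta_k(t)|\leq C\|H\|_\eta\,e^{-k/16}L(t).
\]
We put $\cR H=\frac1\pi\Re\sum_k\Delta_k$, and the identity follows from \eqref{eq:poisson}. If $w$ converges in $\cK$, then $H_w$ converges locally uniformly with $\|H_w\|_\eta$ bounded. So each $\Delta_k(t)$ converges and the series is dominated. This proves the lemma.

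Now let $P$ have property (W), and put $\xi_P=s^mP_1G^n\gamma_0$. For $\sigma\geq\frac12$ one has $\Re\frac{\Gamma'}\Gamma(s)\geq\frac{\Gamma'}\Gamma(\frac12)>-2>-\log8$. With Stirling's formula this gives $\Re\frac{G'}G(s)\geq cL(t)$ for some $c>0$. So for any given $D$, and all large $n\geq m$,
\[
\Re\frac{\xi_P'}{\xi_P}(s)\geq\pi D\,L(t)\qquad(\sigma>\tfrac12).
\]
This positive harmonic function is $O(\log\sigma)$ as $s\to+\infty$ on the real axis, so its Herglotz representation has no linear term. It is therefore $\cP\mu(s-\frac12)$ for a positive measure $\mu$. As $\pi\mu$ is the vague limit of its restrictions to vertical lines, $\mu\geq DL\,dt$.

Take $\eta=\min(\frac1{16},\frac12-\delta)$, and apply Lemma \ref{lem:fix} to $\cT w=\cT_0w+\cR H_w$, with $D$ large enough. By \eqref{eq:split2} and Lemma \ref{lem:sample} we obtain, for $\sigma>2$,
\[
\sum_k\Re\frac1{s-\frac12-it_k}=\Re\frac{\xi_P'}{\xi_P}(s)-\Re\sum_p\frac{c_p\log p}{p^s},\qquad c_p=\frac{H_w(\log p)}{\sqrt p}=O(p^{-\delta}).
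\]
By Lemma \ref{lem:fe}, the function $\xi_P\exp(\sum c_pp^{-s})$ is entire of finite order, satisfies the functional equation, and has exactly the zeros $\frac12+it_k$. As at the end of section \ref{sec:5}, the function \eqref{eq:F} belongs to $\cS$. This completes the proof of Theorem \ref{thm:rh}.

\section{Random signs}\label{sec:7}

We turn to Theorem \ref{thm:random}. Part (a) rests on an observation of Wintner \cite{wintner}. The coefficients of $P=\prod(1+a_pp^{-s})$ are orthogonal random variables bounded by $1$. So
\[
\EE\int_1^\infty\Big|\sum_{n\leq x}a_P(n)\Big|^2x^{-2-\epsilon}\,dx<\infty
\]
for each $\epsilon>0$. By partial summation and Cauchy--Schwarz, $\theta(P)=\frac12$ almost surely, and Theorem \ref{thm:main} applies.

For part (b) we need a nearby product with property (W). Let $\kappa\geq\frac12$ and $\alpha_p=a_pp^{-1/2}\log p$, so that $\alpha_p^2\leq p^{-1}\log p$. Fix a rational $0<\eta\leq\frac1{16}$, put $\epsilon=\eta/4$, and fix an integer $K\geq1/\epsilon$. Let $\varphi$ be smooth, real, even and supported in $[-1,1]$, with integral $1$ and vanishing moments of orders $1,\dots,K$. Then $|1-\wt\varphi(t)|+|\wt\varphi\,'(t)|=O(\min(1,|t|^K))$. We put
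\[
H(u)=\sum_{p>e^4}\alpha_p\,p^\epsilon\varphi\big(p^\epsilon(u-\log p)\big),\qquad
S_x(t)=\sum_{e^4<p\leq x}\alpha_p\,p^{-it}\big(1-\wt\varphi(tp^{-\epsilon})\big).
\]

The squared moduli of the terms of $S_x(t)$ add up to $O(L(t))$. By Hoeffding's inequality, $|S_x(t)|>BL(t)$ has probability $O(e^{-cB^2L(t)})$. Now let $M\leq2+|t|\leq M+1$, with $M$ an integer. The primes $p>M^{3K}$ contribute $O(1)$ absolutely, and $S_x'(t)=O(M^K)$. So it is enough to test $M^{O(1)}$ pairs $(x,t)$. Taking $B$ large, the Borel--Cantelli lemma shows that almost surely $\sup_x|S_x(t)|=O(L(t))$.

Similarly, for $u\in[k,k+1]$ and $j\leq2$, the squares of the terms of $H^{(j)}(u)$ add up to $O(e^{6\epsilon k})$, while $H^{(j+1)}(u)=O(e^k)$. Testing $O(e^k)$ points against the threshold $e^{4\epsilon k}$, we see that $\|H\|_\eta<\infty$ almost surely.

By \eqref{eq:poisson} and dominated convergence, we have for $\Re(z)>1$
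\[
\Re\sum_{p>e^4}\alpha_pp^{-z}-\Re\int_0^\infty H(u)e^{-zu}\,du=\frac1\pi\,\cP(\Re S_\infty)(z).
\]
Let $P_*(s)=\exp\big(\sum_{p>e^4}a_pp^{-s}-\sum_pH(\log p)p^{-1/2-s}\big)$. With Lemma \ref{lem:sample} the last identity becomes
\[
-\Re\frac{P_*'}{P_*}\big(\tfrac12+z\big)=\cP\big(\tfrac1\pi\Re S_\infty+\cR H\big)(z).
\]
The right side is harmonic for $\Re(z)>0$ and is $O(\log(e+|z|))$. So $P_*$ continues without zeros to $\sigma>\frac12$ and has property (W). As $a_{P_*}(p)=a_p+O(p^{\eta-1/2})$ and $\eta$ is arbitrarily small, Theorem \ref{thm:rh} gives (b).

For part (c) the idea is that a sum of a positive function over the zeros cannot be Gaussian; compare \cite{hr}. Let $\kappa<\frac12$. Fix a smooth even function $f$, positive on $(-1,1)$ and zero elsewhere, with $\wt f\geq0$. Let $0<\alpha<\frac12$ be rational, let $T$ run over the powers of $2$, and put $R=\alpha\log T$. We consider
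\[
S(t)=\sum_p\varepsilon_px_p\cos(t\log p),\qquad x_p=\frac{\log p}{\sqrt p\,(\log2p)^\kappa}\,f\Big(\frac{\log p}R\Big).
\]
We shall use the mean value theorem: $\int_I|\sum_{n\leq T}d_nn^{-it}|^2dt=O(T\sum|d_n|^2)$ for any interval $I$ of length $O(T)$.

\begin{lemma}\label{lem:large}
Almost surely, for every such $\alpha$ and every integer $B\geq1$, the set of $t\in[T,2T]$ with $S(t)\geq B\log T$ has measure $T^{1-o(1)}$.
\end{lemma}

Write $S=S_1+S_2$, where $S_1$ contains the primes $p>T^{\alpha/4}$, and condition on the signs in $S_2$. By the mean value theorem, $|S_2|\leq C_0\log T$ on a set $\Omega\subset[T,2T]$ of measure at least $T/2$, with $C_0$ depending only on $f$. Let $\Psi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\lambda=(B+C_0)\log T$ and
\[
Y=\frac1T\int_\Omega\Psi(S_1(t)-\lambda)\,dt .
\]
The set in the lemma has measure at least $TY$.

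With sums over $p>T^{\alpha/4}$, let $r(t)=\frac12\sum x_p^2\cos(t\log p)$. Then
\[
r(0)\asymp R^{2-2\kappa},\qquad\sum x_p^3=O(T^{-\alpha/9}),\qquad\frac1T\int_{-4T}^{4T}r(t)^2\,dt=O\Big(\sum x_p^4\Big)=O(T^{-\alpha/5}).
\]
The covariance of $S_1(t)$ and $S_1(t')$ is $r(t-t')+r(t+t')$. Let $q=\EE\,\Psi(X-\lambda)$, where $X$ is a centered Gaussian variable of variance $r(0)$. Then $q\geq\exp(-C(\log T)^{2\kappa})=T^{-o(1)}$. This is where $\kappa<\frac12$ is used.

By Lindeberg's replacement argument, changing the signs into standard Gaussian variables changes $\EE\,\Psi(S_1(t)-\lambda)\Psi(S_1(t')-\lambda)$ by $O(\sum x_p^3)$. For centered Gaussian vectors, the expectation of a function with bounded second derivatives is a Lipschitz function of the covariance matrix. So this expectation equals
\[
q^2+O\big(T^{-\alpha/9}+|r(t-t')|+|r(t+t')|+|r(2t)|+|r(2t')|\big).
\]
Likewise $\EE\,\Psi(S_1(t)-\lambda)=q+O(T^{-\alpha/9}+|r(2t)|)$. Integrating, we get $\EE(Y-q|\Omega|/T)^2=O(T^{-\alpha/10})$. Hence $Y\geq q/4$ except with probability $O(T^{-\alpha/11})$, and the lemma follows by Borel--Cantelli.

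Fix signs for which Lemma \ref{lem:large} holds, and let $F\in\cS$ satisfy $a_F(p)=a_p+O(p^{-\delta})$. Put $h(z)=\int f(u/R)e^{zu}\,du$. The explicit formula for $F$ gives, for $t\in[T,2T]$,
\begin{equation}\label{eq:explicit}
\sum_\rho h(\rho-\tfrac12-it)=-2\Re\sum_n\frac{b_F(n)\log n}{n^{1/2+it}}\,f\Big(\frac{\log n}R\Big)+O_F(\log T).
\end{equation}
Here $\rho$ runs over the nontrivial zeros, and the error term contains the gamma factor and the pole.

We compare the right side with $-2S(t)$. By \eqref{eq:powers}, the powers $p^j$ with $j\geq3$ contribute $O(1)$. There remain two Dirichlet polynomials $\sum d_nn^{-it}$: one over the primes, coming from $a_F(p)-a_p$, and one over their squares. Cut each into blocks $D_l$ with $e^{l-1}<n\leq e^l$, where $1\leq l\leq R+1$. In a block $\sum|d_n|^2=O(e^{-\epsilon l})$, with $\epsilon=\min(\delta,\frac13)$.

Let $k=\lfloor l^{-1}\log T\rfloor$. The mean value theorem applied to $D_l^k$, with unique factorization, gives $\int_T^{2T}|D_l|^{2k}dt=O(T\,k!\,(\sum|d_n|^2)^k)$. So, for large $T$, the set where $|D_l|>l^{-2}\log T$ has measure
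\[
O\Big(T\big(Cl^3e^{-\epsilon l}/\log T\big)^k\Big)=O(Te^{-\epsilon lk/2})=O(T^{1-\epsilon/4}).
\]
Outside a set of measure $O(T^{1-\epsilon/5})$, the right side of \eqref{eq:explicit} is therefore $-2S(t)+O_F(\log T)$. By Lemma \ref{lem:large} with $B$ large, it is at most $-2$ on a set of measure $T^{1-o(1)}$.

The zeros on the critical line contribute nonnegative terms to \eqref{eq:explicit}. For $|\Re(z)|\leq\frac12$ we have $h(z)=O(RT^{\alpha/2}(1+|z|)^{-3})$, so the zeros with $|\Im(\rho)|>3T$ contribute $o(1)$. On the set just found, the sum of $|h(\rho-\frac12-it)|$ over the zeros off the line with $|\Im(\rho)|\leq3T$ is thus at least $1$. Integrating in $t$, we see that there are at least $T^{1-\alpha/2-o(1)}$ such zeros, and by symmetry half of them lie in $\sigma>\frac12$. As $\alpha$ is arbitrarily small, and the total number of zeros is $O(T\log T)$, part (c) is proven.

\section{Appendix: a remark on polynomial Euler factors}

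The Euler factors of \eqref{eq:F} are allowed by Selberg's axioms, but they are not of the shape met in arithmetic. Theorem \ref{thm:main} does not depend on this latitude.

\begin{theorem}
Let $P$, $\delta$ and $Z$ be as in the converse part of Theorem \ref{thm:main}, and suppose that $a_P(p)$ is bounded. For every large $Q$, and then every large $n$, there is an $F\in\cS$ with gamma factor $G^n$, $\delta$-close to $P$ and vanishing on $Z$, of the form
\[
F(s)=\prod_p\prod_{j=1}^{2n}(1-\alpha_{j,p}\,p^{-s})^{-1},\qquad|\alpha_{j,p}|=1 .
\]
\end{theorem}

For even $d\geq4$ and $|c|\leq\frac12$, let $V_{d,c}(X)=1-cX-\overline cX^{d-1}+X^d$. The function $e^{-id\phi/2}V_{d,c}(e^{i\phi})$ is real, and it alternates in sign at the multiples of $2\pi/d$. So all roots of $V_{d,c}$ have modulus one.

Fix an integer $k>2\sup|a_P(p)|$. In section \ref{sec:4} we replace $P$ by
\[
\prod_pV_{4,a_P(p)/k}(p^{-s})^{-k}\;\prod_p(1+p^{-js})^{-1},\qquad j=2n_1-4k\geq4 .
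\]
The first product has the same prime coefficients as $P$, hence the same $\theta$ by \eqref{eq:powers}. The second has no zero in $\sigma\geq\frac12$, and its logarithmic derivative is bounded there uniformly in $j$. So \eqref{eq:h} and Proposition \ref{prop:cont} hold unchanged.

In section \ref{sec:5} let $d=2n_2$. Consider $c=\sum c_p\delta_p\in\cW$ with $|c_p|\leq\frac12$, and $c_p=0$ for $p<y_0$. Let $c+\Theta(c)\in\cW$ be the measure on prime powers with transform $-\sum_p\log V_{d,c_p}(p^{-s})$. Expanding the logarithm, we find for $y_0\geq100$
\[
\|\Theta(c)-\Theta(c')\|\leq3\,y_0^{-\sigma_0}\|c-c'\|,\qquad\|\Theta(0)\|\leq\log\zeta(d\sigma_0).
\]

Increasing $y_0$ does not increase $C_1$ or the constants in \eqref{eq:pointwise}. Take $r$ so small that \eqref{eq:pointwise} gives $|c_p|\leq\frac12$ for $c=-\Pi v$ and $\|v\|\leq4r$. Then take $y_0$ and $n_2$ so large that, on this ball, $v\mapsto\Theta(-\Pi v)$ has norm at most $r/2$ and Lipschitz constant at most $\frac1{10}$. Finally take $Q$ large.

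For $\|g\|\leq r/2$, the right side of \eqref{eq:contraction} remains a contraction of the ball when $g$ is replaced by $g-\Theta(-\Pi v)$. So Proposition \ref{prop:primes} holds with $r/2$ in place of $r$, and with $\prod_pV_{d,c_p}(p^{-s})^{-1}$ in place of $\exp(\wh c)$. The product $\xi_1\xi_2^N$ then gives an $F$ whose Euler factors have degree $4k+j+2Nn_2=2n$, as required.

\end{document}
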